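\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{rdlem}{Reduction Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\def\R{\mathbb{R}}
\def\Om{\Omega}
\def\Si{\Sigma}
\def\tg{\tilde{g}}
\def\go{g^{\circ}}
\def\m{\mathfrak{m}}
\def\ep{\varepsilon}
\def\na{\nabla}
\def\pd{\partial}
\def\vp{\varphi}
\def\Lie{\mathcal{L}}
\def\Q{\mathcal{Q}}
\def\D{\mathcal{D}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On Minimal Mass Extensions outside a Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
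R. Bartnik conjectured that his quasi-local mass is attained by a unique static vacuum extension. We prove this for all boundary data close to those of a strictly mean convex, strictly outer-minimizing surface around the horizon of a Schwarzschild manifold of any positive mass. No symmetry is assumed, and the minimization is global: the competing extensions are not assumed to be close to the static one, or to obey any bound on their geometry or topology.
\end{abstract}

\section{Introduction}

Bartnik \cite{B89} measures the mass of a bounded region in a time-symmetric initial data set by the least total mass that an isolated system containing the region can have. In the boundary formulation \cite{B02}, one is given a metric $\gamma$ and a function $H$ on a closed surface $\Si$. An {\em extension} of $(\gamma,H)$ is an asymptotically flat $3$-manifold $(M,g)$ with $\pd M=\Si$ and scalar curvature $R_g\ge0$, such that
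$$ g|_{\Si}=\gamma \quad\mbox{and}\quad H(\Si,g)\le H. \eqno({\bf bd}) $$
The mean curvature is taken with respect to the normal pointing into $M$. To keep $\Si$ from being hidden behind a thin neck, we follow Bray \cite{Bray} and ask that it be {\em outer-minimizing}: no surface enclosing $\Si$ has less area. Writing $\m$ for the ADM mass, we set
$$ m_B(\gamma,H)=\inf\{\m(g)\ |\ (M,g)\mbox{ is an extension of $(\gamma,H)$ with $\Si$ outer-minimizing}\}. $$
The definition is hard to use unless one can say what realizes the infimum. Bartnik's answer \cite{B89,B02}, for data that bound a region of nonnegative scalar curvature and have $H>0$, is the following.

\vspace{.2cm}
\noindent\underline{Minimal Mass Extension Conjecture}:\\
\indent\emph{The infimum is attained by a unique extension, and this extension is static vacuum.}
\vspace{.2cm}

It is known that a minimizer is static under suitable hypotheses \cite{Corvino,AJ}, and that the conjecture cannot hold for all data \cite{AJ,A23}. Most positive results concern the existence of a static extension. Miao \cite{M03} constructed one for reflection symmetric data near the Euclidean unit sphere. The symmetry assumption was removed, and other Euclidean surfaces were treated, in \cite{AK,A15,AH22,AH26}. Existence near generic analytic surfaces in a static background is proved in \cite{AH24}, and near round spheres in Schwarzschild in \cite{AAEH,El}. Recently An and Huang \cite{AH26} proved that a strictly stable static metric minimizes mass among the extensions that are $C^{2,\alpha}$ close to it, and they applied this near Euclidean exterior regions. These results bound $m_B$ only from above, since they say nothing about extensions far from the static one.

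In this paper we prove the matching lower bound, in the strong field regime. Fix any $m>0$, put $a=m/2$ and $r=|x|$, and let
$$ g_m=\Big(1+\frac ar\Big)^4\delta,\qquad V_m=\frac{1-a/r}{1+a/r} $$
be the Schwarzschild metric and its static potential. Let $B_r$ and $S_r$ denote the open coordinate ball and its boundary, so that $S_a$ is the horizon. Let $\Om\subset\R^3$ be a bounded domain containing $\bar B_a$, with smooth connected boundary $\Si$, and put $E=\R^3\setminus\Om$.

\begin{mainthm}
There is a $C^\infty$ neighborhood $U$ of $(g_m|_\Si,H(\Si,g_m))$ such that the following hold for every $(\gamma,H)\in U$.
\begin{enumerate}
\item[(a)] There is a static vacuum metric $\go$ on $E$, close to $g_m$, with $\go|_\Si=\gamma$ and $H(\Si,\go)=H$.
\item[(b)] Every extension $(M,g)$ of $(\gamma,H)$ with $\Si$ outer-minimizing satisfies $\m(g)\ge\m(\go)$. Equality holds only if there is an isometry from $(M,g)$ onto $(E,\go)$ that fixes $\Si$.
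\item[(c)] If $\Si$ is strictly mean convex and strictly outer-minimizing for $g_m$, then
$$m_B(\gamma,H)=\m(\go),$$
and $(E,\go)$ is the unique minimal mass extension.
\end{enumerate}
\end{mainthm}

\begin{rmk}
Part (c) applies to every $S_r$ with $r>a$, however close to the horizon. So the conjecture holds near every round sphere of radius $s$ with constant $H\in(0,2/s)$. The neighborhood $U$ comes from a compactness argument and is not explicit.
\end{rmk}

The same method evaluates Bartnik's original definition, in which extensions are smooth and have no horizon outside the region. Here no condition on the shape of $\Si$ is needed.

\begin{theorem}\label{original}
Let $g_\Om$ be a metric with $R\ge0$ on a neighborhood of $\bar\Om\setminus B_{a/2}$, and let $(\gamma,H)$ be its data on $\Si$. Let $\mathcal{PM}$ be the class of smooth asymptotically flat manifolds with $R\ge0$ and boundary $S_{a/2}$ that contain $(\bar\Om\setminus B_{a/2},g_\Om)$ and whose closed minimal surfaces all lie in $\Om$. If $g_\Om$ is sufficiently close to $g_m$ in $C^\infty(\bar\Om\setminus B_{a/2})$, then the infimum of the mass over $\mathcal{PM}$ equals $\m(\go)$.
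\end{theorem}

Section \ref{linear} treats the second variation of the mass at $g_m$ and proves (a). In Section \ref{converge} we use the Penrose inequality to show that an extension of mass nearly $m$ is close to $\go$, in suitable harmonic coordinates, outside an exceptional set. This part owes much to the stability theorems of Dong and Song \cite{DS} and Dong \cite{Dong}. The exceptional set may have arbitrary volume and topology, and it may affect the mass as much as the second variation does. Section \ref{expand} overcomes this with two mass formulas. Witten's formula, weighted by the static potential, shows that the exceptional set contributes with the right sign. The formula of Bray, Kazaras, Khuri and Stern \cite{BKKS} then controls the metric itself. The argument by normalization and contradiction follows the pattern of Bianchi and Egnell \cite{BE}.

\section{Preliminary}\label{prelim}

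Manifolds are smooth, connected and orientable. {\em Asymptotically flat} means complete with one end, with $R_g\in L^1$ and $g-\delta\in C^{2,\alpha}_{-q}$ in a chart at infinity, for some $\alpha\in(0,1)$ and $q\in(\frac12,1)$. No uniformity of these conditions is assumed for the competing extensions. A metric is {\em static vacuum} if there is a function $V>0$, tending to $1$ at infinity, with $V\,Ric=\na^2V$ and $\Delta V=0$. We quote four results.

\begin{fact}[{\cite[Lemma 4.1]{HI}, \cite{Bray}}]\label{penrose}
Let $(X,g)$ be asymptotically flat with $R_g\ge0$ and with empty or minimal boundary. Its exterior region, the metric completion of the part outside all compact immersed minimal surfaces, is diffeomorphic to $\R^3$ minus finitely many balls. The boundary of this region is minimal and has area at most $16\pi\m(g)^2$.
\end{fact}

In the next two statements, $(X,\tg)$ is asymptotically flat, scalar flat, diffeomorphic to $\R^3$ minus finitely many balls, and has minimal boundary. (Fact \ref{bkks} is stated in \cite{BKKS} for exterior regions. Its proof uses only their topology and the minimality of their boundary.)

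\begin{fact}[{\cite[Theorem 1.2]{BKKS}}]\label{bkks}
There are harmonic functions $u=(u^1,u^2,u^3)$, with zero Neumann data, asymptotic to any given asymptotically flat coordinates. They satisfy
$$16\pi\m(\tg)\ge\int_X\frac{|\na^2u^\alpha|^2}{|\na u^\alpha|},\qquad\alpha=1,2,3.$$
\end{fact}

\begin{fact}[\cite{Witten,GHHP,Herzlich}]\label{witten}
There is a spinor $\psi$ with $D\psi=0$, asymptotic to any given constant unit spinor, that satisfies the local boundary condition $i\nu\cdot\psi=\psi$. It has $\pd_\nu|\psi|^2=0$ on $\pd X$, and the flux of $\na|\psi|^2$ at infinity is $8\pi\m(\tg)$.
\end{fact}

\begin{fact}[{\cite[Theorem 3]{AH24}}]\label{anhuang}
Suppose that every solution $(h,v)\in C^{2,\alpha}_{-q}(E)$ of the static vacuum equations linearized at $(g_m,V_m)$, with $h|_\Si=0$ and $H'(h)=0$, has the form $(\Lie_Zg_m,ZV_m)$, where $Z=0$ on $\Si$ and $Z$ differs from a Euclidean Killing field by an element of $C^{3,\alpha}_{1-q}$. Then all data close to those of $g_m$ in $C^{2,\alpha}\times C^{1,\alpha}$ are realized by static vacuum pairs, and these tend to $(g_m,V_m)$ in $C^{2,\alpha}_{-q}$ as the data converge.
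\end{fact}

We also need two identities. The sign $\equiv$ means equality up to a divergence. For any metric, spinor $\psi$ and function $W$, the Lichnerowicz formula gives
\begin{equation}\label{SW}
S_W:=4W|\na\psi|^2+4\,\mathrm{Re}\langle\na_{\na W}\psi+\na W\cdot D\psi,\psi\rangle\ \equiv\ 4W|D\psi|^2-WR|\psi|^2 .
\end{equation}
The spinor of Fact \ref{witten} satisfies $\Delta|\psi|^2=2|\na\psi|^2$. Hence $|\psi|\le1$, and if $W-1\in C^1_{-q}$ with $q>\frac12$, then
\begin{equation}\label{Wmass}
16\pi\m(\tg)=\int_XS_W=\int_X4W|\na\psi|^2+2\langle\na W,\na|\psi|^2\rangle .
\end{equation}
Next, for an asymptotically flat metric on $\R^3$ and a Cartesian coordinate $y$,
\begin{equation}\label{stern}
\int_{\R^3}\frac{|\na^2y|^2-(\Delta y)^2}{|\na y|}=16\pi\m-\int_{\R^3}R\,|\na y| .
\end{equation}
Indeed, as in \cite{BKKS}, the Bochner formula and the Gauss equation show that the integrand on the left equals $2\dv(\na|\na y|-\Delta y\,\na y/|\na y|)-(R-2K)|\na y|$, where $K$ is the Gauss curvature of the level planes. For metrics that are Euclidean outside a compact set, (\ref{stern}) follows from the Gauss--Bonnet theorem. The general case follows by cutting off at infinity. Both sides are continuous in $C^2_{-q'}$ for $q'>\frac12$, because the mass cancels the integral of the linear part of $R$.

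The next lemma lets us work with smooth manifolds. See \cite{J,Mc} for related constructions.

\begin{rdlem}
Let $\go$ be a metric with $R\ge0$ near $\bar\Om$, or near $\bar\Om\setminus B_{a/2}$, and let $(M,g)$ be an extension of its data on $\Si$. Glue the two in Gaussian coordinates to get a Lipschitz metric $g$ on a manifold $X$. Then there are smooth asymptotically flat metrics $g^{(i)}$ on $X$, with $R\ge0$ and $g^{(i)}=\go$ inside $\Si$, such that $\m(g^{(i)})\to\m(g)$ and $g^{(i)}\to g$ uniformly on $X$ and smoothly on compact subsets of $M\setminus\Si$.
\end{rdlem}

\begin{proof}
Write $\go=dt^2+\gamma^\circ_t$ and $g=dt^2+\gamma_t$ near $\Si=\{t=0\}$. For small $t_0>0$, use $\gamma^\circ_t$ for $t\le t_0$ and
$$\gamma_t+\theta(t)\{\gamma^\circ_{t_0}-\gamma_{t_0}-Ct_0(t-t_0)\gamma^\circ_{t_0}\}$$
for $t\ge t_0$, where $\theta$ is a fixed cutoff. If $C$ is large, the mean curvature does not increase across $t=t_0$. Away from this corner, $R\ge-O(t_0)$. Mollify the corner as in \cite[Section 3]{M02}, at a much smaller scale. We get smooth, uniformly Lipschitz metrics $g'$. The negative part $R^-$ of their scalar curvature is supported where $t\ge t_0/2$ in a fixed collar, and tends to $0$ in $L^4$ as $t_0\to0$.

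On $(M,g')$ let $h$ be harmonic, with $h=0$ on $\Si$ and $h\to1$ at infinity. Let $p$ vanish on $\Si$ and at infinity and solve $-8\Delta p=f$. Here $f\ge2R^-$ is smooth, is supported in the collar, and tends to $0$ in $L^4$ and smoothly away from $\Si$. By the $W^{2,4}$ estimate and the Hopf lemma, $0\le p\le\epsilon h$ with $0<\epsilon\to0$. Put $v=1+p-2\epsilon h$. Choose a smooth concave nondecreasing function $\Theta$ that is constant near $1$ and is the identity on the values that $v$ takes outside $\{t<t_0/2\}$. Then $\Theta(v)$ is superharmonic and extends as a constant inside $\Si$. The metrics $(\Theta(v)/\Theta(1))^4g'$ have the required properties.
\end{proof}

The case of equality will be detected through the following notion.

\begin{definition}
Let $\go$ be an asymptotically flat metric on $\R^3$, and let $(X,g)$ contain $(\Om,\go)$. A {\em $\sigma$-chart} is a smooth function $\eta:X\to[0,1]$, equal to $1$ near infinity, together with a smooth map $u:\{\eta>0\}\to(\R^3,\go)$, such that $\frac12g\le u^*\go\le2g$, $u$ is injective outside a set of volume at most $\sigma$, and
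$$\int_{\{\eta>0\}}\big(|\na\eta|^2+|\na du|^2+|u^*\go-g|^6\big)+\int_{\Om\cap\{\eta>0\}}\min(1,|u-x|^2)\le\sigma .$$
\end{definition}

\begin{lemma}\label{rigid}
In the Reduction Lemma, let $\go$ be an asymptotically flat metric on $\R^3$. If a subsequence of the $g^{(i)}$ have $\sigma_i$-charts with $\sigma_i\to0$, then there is an isometry from $(M,g)$ onto $(E,\go)$ that fixes $\Si$.
\end{lemma}

\begin{proof}
By the Sobolev inequality of $(X,g)$, $1-\eta_i\to0$ in $L^6$. The product of $\eta_i$ with any fixed truncation of $u_i$ is bounded in $H^1_{loc}$, and the limits have a common Lipschitz constant. So a subsequence of the $u_i$ converges almost everywhere to a Lipschitz map $u:X\to\R^3$ that is the identity on $\Om$. On compact subsets of $M\setminus\Si$, $\eta_i\,du_i$ is bounded in $H^1$. Hence $u^*\go=g$ and $\na du=0$ there, and $u$ is a smooth local isometry.

Fatou's lemma and the almost injectivity give $\vol u^{-1}(A)\le\vol A$ for open $A\subset\R^3$. Thus $u$ maps $M\setminus\Si$ injectively into $E\setminus\Si$. It is onto, since paths lift by completeness.
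\end{proof}

\section{Linearization at the Schwarzschild Metric}\label{linear}

Fix radii $a<b_0<b_1<b$ with $\bar B_b\subset\Om$. Let $\D$ be the space of fields in $L^6(\R^3)$ with gradient in $L^2$. For a smooth symmetric tensor $h$ with compact support in $\{r>b_1\}$, let $\Q(h)$ be the coefficient of $t^2$ in
$$-\int V_mR_{g_m+th}\,dv_{g_m+th}.$$
After an integration by parts, $\Q$ extends continuously to all $h\in\D$ that vanish on $B_{b_1}$. The next statement is a form of the classical positivity of energy for perturbations of Schwarzschild \cite{RW,Moncrief}. We need it at low regularity, and we prove it in Bartnik's quasi-spherical gauge \cite{B93}.

\begin{proposition}\label{stable}
Let $h\in\D$ vanish on $B_{b_1}$ and satisfy $R'(h)=0$ weakly. Then $\Q(h)\ge0$. If $\Q(h)=0$, then $h=\Lie_Zg_m$ for some $Z\in H^1_{loc}$ that vanishes on $B_{b_1}$.
\end{proposition}

\begin{proof}
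Write $V=V_m$ and $g_m=V^{-2}ds^2+s^2g_{S^2}$, and put $\rho=V^2=1-2m/s$. Both $\Q$ and the constraint are rotation invariant, so we may treat separately the component of $h$ of each spherical harmonic degree $\ell$. (In the case of equality, the resulting vector fields can be summed in $H^1_{loc}$ by Korn's inequality.) Put $\lambda=\ell(\ell+1)$ and $\Lambda=\lambda+1$.

The part of $h$ tangent to the spheres has the form $s^2(fg_{S^2}+\Lie_Ug_{S^2})$, where $f$ and $U$ depend linearly on $h(s,\cdot)$. Put $Z=-\frac12sf\pd_s-U$. Then $h+\Lie_Zg_m$ is the velocity at $t=0$ of
$$g_t=N^2ds^2+s^2\,|d\theta+ts^{-1}\beta\,ds|^2_{S^2},\qquad N^{-1}=V(1+tn),$$
for a function $n$ and a vector field $\beta$ tangent to the spheres. By Hardy's inequality, $h\mapsto(n,\beta)$ is bounded from $\D$ to $L^2(ds\,dA_{S^2})$.

Let $\vartheta=\dv\beta$, and let $\mathring\na\beta$ be the symmetric trace-free part of $\na\beta$, both on the unit sphere. The spheres have mean curvature $H=(2-t\vartheta)/(sN)$ in $g_t$, and the Gauss and Riccati equations give
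\begin{equation}\label{qs}
s^2NR_{g_t}=2N-2\Delta_{S^2}N-2s^2(\pd_s-ts^{-1}\beta)H-\tfrac32s^2NH^2-t^2N^{-1}|\mathring\na\beta|^2 .
\end{equation}
Multiply by $V$ and integrate by parts. The integrand becomes
$$\frac2{1+tn}+(1+tn)\Big\{(1-\rho)(2-t\vartheta)+\tfrac12\rho(2-t\vartheta)^2-t^2\rho|\mathring\na\beta|^2\Big\}.$$
Since $g_m$ is a critical point, the coefficient of $t^2$ depends only on the velocity of the path. For compactly supported $h$, diffeomorphism invariance gives $\Q(h)=\Q(h+\Lie_Zg_m)-\int(ZV)R'(h)$. By continuity, our $h$ therefore satisfies
\begin{equation}\label{Qform}
\Q(h)=\iint\Big\{-2n^2+(1+\rho)n\vartheta+\rho\big(|\mathring\na\beta|^2-\tfrac12\vartheta^2\big)\Big\}\,ds\,dA_{S^2}.
\end{equation}
Put $e=2n-\vartheta$, so that the variation of $H$ is $Ve/s$. By (\ref{qs}), the constraint reads
\begin{equation}\label{constr}
\pd_s(s^2Ve)=-s(\Lambda-3\rho)\,n/V .
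\end{equation}
In particular $e\in H^1_{loc}$. If $\ell=0$, then $\beta=0$ and $e=2n$, and (\ref{constr}) gives $n=0$.

Let $\ell\ge1$, and let $\beta_0$ be the divergence-free part of $\beta$. The Bochner formula on $S^2$ turns (\ref{Qform}) into $\Q(h)=\iint(I+\rho|\mathring\na\beta_0|^2)$, where
$$\lambda I=2(\lambda-2)\rho n^2-(\lambda+(\lambda-4)\rho)\,ne-\rho e^2 .$$
For any function $c(\rho)$, (\ref{constr}) gives
$$\pd_s(cs\rho e^2)=\big((1-\rho)c'-3c\big)\rho e^2-2c(\Lambda-3\rho)\,ne .$$
Take $\kappa=\lambda/(2\Lambda^2)$ and $c=\frac13+(\lambda-2)(\frac1{6\Lambda}+\kappa\rho)$. Then
$$\lambda I-\pd_s(cs\rho e^2)=(\lambda-2)\rho\Big\{2n^2-\Big(\frac2\Lambda+6\kappa\rho\Big)ne+\Big(\frac1{2\Lambda^2}+4\kappa\rho\Big)e^2\Big\}.$$
The form in braces is positive definite, since its discriminant is $\kappa\rho\,(24/\Lambda+36\kappa\rho-32)<0$. The total derivative integrates to zero because $e\in L^2$. So $\Q(h)\ge0$. If $\ell\ge2$, equality forces $n=e=0$ and $\beta_0=0$.

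If $\ell=1$, then $h$ is always a Lie derivative. For $f(s,\cdot)$ of degree one, the field $sf\pd_s+\na_{S^2}f$ preserves the gauge and changes $Ve/s$ by $6mf/(s^2V)$. So we can arrange $e=0$, and (\ref{constr}) then gives $n=\vartheta=0$. Finally $\beta_0$ is a Killing field on each sphere, and it is removed by the field $-\int s^{-1}\beta_0\,ds$.
\end{proof}

\begin{proof}[Proof of part (a) of the Main Theorem]
We use the observation of \cite{AH26} that stability removes the kernel. Let $(h,v)$ be as in Fact \ref{anhuang}. After subtracting a compactly supported trivial solution, all components of $h$ vanish on $\Si$. Extend $h$ by zero and $v$ in any smooth way. Since $H'(h)=0$, we have $R'(h)=0$ weakly across $\Si$. The linearized equations say that $2\Q(h,k)=\int vR'(k)$ for all $k\in C_c^\infty(E\setminus\Si)$. Letting $k\to h$ in $\D$ gives $\Q(h)=0$.

So $h=\Lie_Zg_m$. In $\Om$ the field $Z$ is Killing and vanishes on an open set, hence $Z=0$ on $\Om$ and on $\Si$. Its regularity and asymptotics follow from $\na^2Z=Rm*Z+\na h$. Finally $v-ZV_m$ is a static potential that tends to zero, so it vanishes. Thus Fact \ref{anhuang} applies.
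\end{proof}

In the gauge used in \cite{AH24} the boundary value problem is elliptic (see also \cite{M03,AK}). By Schauder theory, the solutions are smooth up to $\Si$, and they converge in $C^\infty_{loc}(E)$ when the data converge smoothly to those of $g_m$. From now on $q$ is their fixed decay rate.

It is convenient to fill in the static extensions. Fix a smooth radial function $\phi_*$ on $\R^3$ that equals $1+a/r$ for $r\ge a/2$ and is strictly superharmonic in $B_{a/2}$. Put $g_*=\phi_*^4\delta$ and $\mu_*=-8\Delta\phi_*\,dx$, a measure of total mass $16\pi m$. Fix also a smooth positive function $V_*$ that equals $V_m$ for $r\ge b_0$.

\begin{lemma}\label{model}
Let $(\gamma_j,H_j)$ converge smoothly to the data of $g_m$. For large $j$ the static pairs extend to smooth pairs $(\go_j,V_j)$ on $\R^3$, with $R_{\go_j}\ge0$, that converge to $(g_*,V_*)$ in $C^{2,\alpha}_{-q}$ and in $C^\infty_{loc}$.
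\end{lemma}

\begin{proof}
An extension operator gives convergent extensions $(g_j',V_j)$ that agree with $(g_*,V_*)$ in $\Om$ outside a thin collar of $\Si$. It remains to correct the sign of $R_{g'_j}$ in the collar. Let $h_j$ be $g'_j$-harmonic on $\Om\setminus B_{a/4}$, equal to $0$ on $\Si$ and to $1$ on $S_{a/4}$. Then $|\na h_j|\ge c>0$ in the collar.

Let $c_{ij}$ be the supremum of $|R_{g'_j}|$ over the part of the collar where $h_j\le2^{1-i}$. Since $R_{g_j'}$ vanishes on $E$ and tends to $0$ smoothly in the collar, $\sup_i2^{iN}c_{ij}\to0$ for every $N$. Take a nonnegative $\theta\in C_c^\infty(\frac12,4)$ equal to $1$ on $[1,2]$, and define $f_j$ by $f_j=0$ for $t\le0$ and $f_j''(t)=c^{-2}\sum_{i\ge0}c_{ij}\theta(2^it)$. Then $f_j\to0$ smoothly. The function $v_j=1-f_j(h_j)$ is superharmonic, and $-\Delta v_j\ge|R_{g'_j}|$ in the collar. Extend $v_j$ by $1$ on $E$, and cut it off to $1$ inside $B_{a/3}$, where $R_{g_*}$ has a positive lower bound. Take $\go_j=v_j^4g_j'$.
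\end{proof}

\section{Convergence of Competing Extensions}\label{converge}

This section and the next prove the following estimate, with $\go_j$ as in Lemma \ref{model}.

\begin{proposition}\label{key}
Let $(X_j,g_j)$ be asymptotically flat manifolds without boundary, with $R\ge0$, that contain $(\Om,\go_j)$. Assume that $\limsup\m(g_j)\le m$ and that
\begin{equation}\label{area}
\liminf_{j\to\infty}\ \inf\{|\pd F|_{g_j}\ |\ F\subset X_j\mbox{ a compact region containing }B_b\}\ \ge\ |S_b|_{g_m}.
\end{equation}
Then there is $C>0$ such that, along a subsequence, $\sigma_j=C(\m(g_j)-\m(\go_j))$ is nonnegative and $(X_j,g_j)$ has a $\sigma_j$-chart.
\end{proposition}

We drop the index $j$ and pass to subsequences freely. Limits and the symbol $o(\cdot)$ refer to $j\to\infty$. The positive constants $c,C$ do not depend on $j$.

\begin{lemma}\label{cut}
Cutting $X$ along minimal surfaces gives an asymptotically flat manifold $X'$, diffeomorphic to $\R^3$ minus finitely many balls, that contains any given compact subset of $\Om$ for large $j$. Let $w$ solve
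$$-8\Delta_gw+R_gw=0\mbox{ in }X',\qquad\pd_\nu w=0\mbox{ on }\pd X',\qquad w\to1\mbox{ at infinity},$$
and put $\tg=w^4g$. Then $\m(g)\to m$, $\m(\tg)\to0$, and $w\to\omega/\phi_*$ in $C^\infty_{loc}(\Om)$, where $\omega$ is a positive Euclidean harmonic function with $\omega(0)=1$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the radial projection onto $S_a$. In $g_m$ it multiplies areas by at most $J=(2m/s)^2$, and $J\le1-c(r-a)^2$ for $a/2\le r\le b$. Let $F\supset B_{a/2}$ be a compact region. Applying (\ref{area}) to $F\cup\bar B_b$ gives
\begin{equation}\label{outer}
|\pd F\setminus B_b|\ge|F\cap S_b|-o(1).
\end{equation}
Every radial segment from $S_{a/2}$ to $S_b$ meets $\pd F\cap B_b$ or ends in $F$. So, for any fixed continuous $f\ge0$ on $S_a$,
\begin{equation}\label{calib}
\int_{S_a}f\le(1+o(1))\Big\{\int_{\pd F\cap B_b}J\,f\circ\Pi+J(b)\,(\max f)\,|\pd F\setminus B_b|\Big\}+o(1).
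\end{equation}

Take for $F$ the complement of the interior of the exterior region. It contains $B_{a/2}$, because $S_{a/2}$ has negative mean curvature. We have $|S_a|_{g_m}=16\pi m^2$. Fact \ref{penrose} and (\ref{calib}) with $f=1$ show that $\m(g)\to m$, and that the area of $\pd F$ outside any fixed neighborhood of $S_a$ tends to zero. By the monotonicity formula, $\pd F$ eventually misses each compact subset of the connected set $\Om\setminus\bar B_a$. So does $F$, since $S_b\subset F$ would contradict (\ref{outer}). Let $X'$ be the union of $B_b$ and the exterior region. It has the stated topology by Alexander's theorem.

We have $0<w\le1$. Hence $w\to\omega/\phi_*$ in $C^\infty_{loc}(\Om)$, with $\omega\ge0$ harmonic. The metric $\tg$ is scalar flat with minimal boundary, so $\m(\tg)\ge0$. Let $\tilde m=\lim\m(\tg)$. Since $16\pi(\m(g)-\m(\tg))=\int R_gw\,dv_g$, the mean value property gives
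\begin{equation}\label{first}
m-\tilde m\ge\frac1{16\pi}\int\omega\,d\mu_*=m\,\omega(0).
\end{equation}

For a second inequality we use a deformation like the first step of Bray's conformal flow \cite{Bray}. For small $t>0$ put $v=1+t(1-w)\ge1$. The metric $v^4g$ has $R\ge0$, minimal boundary, and mass $\m(g)+t(\m(g)-\m(\tg))$, and $S_{a/2}$ still has negative mean curvature. Put $f=1+4t(1-\omega/2)-Ct^2$, and note that $\phi_*=2$ on $S_a$. If $C$ is large and $t$ is small, then $J\,f\circ\Pi\le v^4+o(1)$ on $B_b\setminus B_{a/2}$, and $J(b)\max f\le1$. Apply (\ref{calib}) to the outermost minimal surface of $v^4g$, and use Fact \ref{penrose}. In the limit,
$$\big(m+t(m-\tilde m)\big)^2\ge m^2\big(1+4t(1-\omega(0)/2)-Ct^2\big).$$
Letting $t\to0$ gives $m-\tilde m\ge m(2-\omega(0))$. Together with (\ref{first}) and $\tilde m\ge0$, this yields $\tilde m=0$ and $\omega(0)=1$.
\end{proof}

From now on, derivatives and integrals on $X'$ refer to $\tg$ unless we say otherwise, and $u:X'\to\R^3$ is the map of Fact \ref{bkks}. It is proper, and a diffeomorphism near infinity, where it fixes the orientation of $X'$.

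Let $z$ be a list of fields on $X'$ whose first entry is $\tg$. Let $z^\circ$ be a list of the same type on $\R^3$ whose first entry is within $\tau$ of $\delta$, where $\tau>0$ is a small fixed number. Where $du$ is invertible and preserves orientation, we take components in the local coordinates $y=u$ and put $\xi=z-z^\circ\circ u$. In our applications $\xi\in C^1_{-q'}$ near infinity for some $q'>\frac12$. Define
$$\mathcal O=\{|\xi|<\tau\},\qquad\ep^2=\int_{\mathcal O}|\pd\xi|^2\,dy .$$
On $\mathcal O$ both $du$ and its inverse are bounded. In particular, the closure of $\mathcal O$ misses $\pd X'$. Let $\eta$ be a fixed smooth function of $|\xi|$ with values in $[0,1]$, equal to $1$ for $|\xi|\le\tau/4$ and to $0$ for $|\xi|\ge\tau/2$. Extended by zero, it is smooth on $X$. For $f$ supported in $\mathcal O$, put $u_\#f(y)=\sum_{u(x)=y}f(x)$. We write $\langle y\rangle=(1+|y|^2)^{1/2}$.

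The next lemma is a variant of \cite[Section 3]{DS}, with everything measured relative to $z^\circ$.

\begin{lemma}\label{good}
Assume $\ep\le1$.
\begin{enumerate}
\item[(i)] $\|f\|_{L^6}\le C\|\na f\|_{L^2}$ for Lipschitz $f$ supported in $\mathcal O$ and tending to $0$ at infinity. Moreover $\|\xi\|_{L^6(\{\eta>0\})}+\|\na\eta\|_{L^2}\le C\ep$.
\item[(ii)] There are sets $G\subset\{\eta=1\}$ and $\mathcal Z\subset\R^3$ with $|\mathcal Z|+\vol(\{\eta>0\}\setminus G)\le C\ep^6$, such that $u:G\to\R^3\setminus\mathcal Z$ is a bijection and $u(\{\eta>0\}\setminus G)\subset\mathcal Z$.
\item[(iii)] $\int_{X'\setminus G}\langle u\rangle^{-2}|\na u|^2\le C\ep^4$.
\item[(iv)] The field $\zeta=u_\#(\eta\xi)$ lies in $\D$. We have $(\zeta,\pd\zeta)\circ u=(\xi,\pd\xi)$ on $G$, and $\int_{\mathcal Z}(|\zeta|+|\pd\zeta|)\le C\ep^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\hat f=(u_\#f^2)^{1/2}$ satisfies $\hat f^6\ge u_\#f^6$ and $|\pd\hat f|^2\le u_\#|\pd f|^2$. The Euclidean Sobolev inequality gives the first claim. Apply it to the product of $|\xi|$ with a cutoff function of $|\xi|$ that equals $1$ on $[0,\tau/2]$ and vanishes near $\tau$. This proves (i). It follows that $\vol\{0<\eta<1\}\le C\ep^6$ and $\int|\na\eta|\le C\ep^4$.

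The function $\mathcal N=u_\#\eta$ equals $1$ near infinity, so $\|\mathcal N-1\|_{L^{3/2}}\le C\|\pd\mathcal N\|_{L^1}\le C\ep^4$. Outside $u(\{0<\eta<1\})$ it takes integer values. Hence
$$\mathcal Z=u(\{0<\eta<1\})\cup\{\mathcal N\ne1\}$$
has measure at most $C\ep^6$, and $\int_{\mathcal Z}\mathcal N\le C\ep^6$ by H\"older's inequality. With $G=\{\eta=1\}\setminus u^{-1}(\mathcal Z)$ we get (ii). Part (iv) follows from (ii) and the Cauchy--Schwarz inequality.

Finally, test $\Delta u^\alpha=0$ against $(1-\eta)\arctan u^\alpha$:
$$\int(1-\eta)\frac{|\na u^\alpha|^2}{1+(u^\alpha)^2}=\int\arctan(u^\alpha)\,\langle\na\eta,\na u^\alpha\rangle\le C\ep^4 .$$
Together with (ii), this gives (iii).
\end{proof}

The function $1/w$ is superharmonic, but it has no uniform bound. Fix a constant $K$ larger than $1+\sup\phi_*+\sup_{B_b}(\phi_*/\omega)$. Put $\phi=\Theta(1/w)$, where $\Theta$ is smooth, bounded, concave, increasing, and equal to the identity on $[0,K]$. Then
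$$\mu:=-8\Delta\phi\,dv\ge0,\qquad\mu(X')=16\pi(\m(g)-\m(\tg)),$$
and $\mu=R_gw\,dv_g$ wherever $\phi<K$. Also $8\int|\na\phi|^2=\int(\phi-1)\,d\mu\le C$. So in the setting of Lemma \ref{good},
\begin{equation}\label{visible}
\int(1-\eta)\,d\mu=-8\int\langle\na\eta,\na\phi\rangle\le C\ep .
\end{equation}
On $B_{a/2}$ we have $\mu\to\omega\mu_*$, which has positive density. If $\ep\to0$, then (\ref{visible}) and the Poincar\'e inequality show that $\eta\to1$ in measure on compact subsets of $\Om$.

For $f\in1+C^2_{-q}(\R^3)$ and $\vp=\phi-f\circ u$, the harmonicity of $u$ gives
\begin{equation}\label{energy}
8\int|\na\vp|^2=\int\vp\,\Big\{d\mu+8\langle\na u^\alpha,\na u^\beta\rangle\,(\pd_\alpha\pd_\beta f)\circ u\;dv\Big\}.
\end{equation}
Put $\varpi(y)=\langle y\rangle^{-1-q}$, so that $\varpi\in L^2\cap L^3$.

\begin{lemma}\label{rough}
We have $\omega=1$. After composing $u$ with a Euclidean isometry, $u\to x$ in $C^\infty_{loc}(\Om)$,
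$$\int_{X'}|\na(\phi-\phi_*\circ u)|^2\to0,\qquad\mbox{and}\qquad\int_{X'}\varpi(u)^2|\na u|^2\le C .$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{good} with $z=\tg$ and $z^\circ=\delta$. The Christoffel symbols of $\tg$ are the components of $-\na^2u^\alpha$, so Fact \ref{bkks} gives $\ep^2\le C\m(\tg)\to0$. It also gives $\na|\na u^\alpha|^{1/2}\to0$ in $L^2$. Since $\eta\to1$ in measure, the Poincar\'e inequality bounds $\na u$ in $L^1_{loc}(\Om)$. After translations, $u\to u_\infty$ in $C^\infty_{loc}(\Om)$, and $u_\infty^*\delta=\omega^4\delta$. By Liouville's theorem $u_\infty$ is a M\"obius map, so
$$|u_\infty(x)-u_\infty(x')|=\omega(x)\omega(x')|x-x'|.$$
Define
$$f(y)=1+\frac1{32\pi}\int\frac{\omega(x')\,d\mu_*(x')}{|y-u_\infty(x')|},\qquad\mbox{so that}\qquad f\circ u_\infty=1+\frac{\phi_*-1}{\omega}.$$

Use this $f$ in (\ref{energy}). Each of the two measures in braces has total variation at most $16\pi m+o(1)$; for the second one this follows from Lemma \ref{good}(i)--(iii). On $B_{a/2}$ their densities converge uniformly to those of $\pm\omega\mu_*$, and $\omega\mu_*$ has mass $16\pi m$. So their sum tends to zero in total variation. As $\vp$ is bounded, $\|\na\vp\|_{L^2}\to0$, and then $\|\eta\vp\|_{L^6}\to0$. Thus $\phi_*/\omega=1+(\phi_*-1)/\omega$ on $B_b$, which means $\omega=1$. Hence $u_\infty$ is an isometry and $f=\phi_*\circ u_\infty^{-1}$. The last bound follows from Lemma \ref{good}(ii) and (iii).
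\end{proof}

We now compare $g$ with $\go$ itself. Let $w^\circ,\tg^\circ,u^\circ,\psi^\circ$ be the conformal factor, scalar flat metric, harmonic map and spinor of the manifold $(\R^3,\go)$. Here $u^\circ(0)=0$, and $\psi^\circ$ is asymptotic to a fixed unit spinor $\psi_*$. Put $\phi^\circ=1/w^\circ$. By linear theory in weighted H\"older spaces, $u^\circ$ is a diffeomorphism that converges to the identity. {\em We use it as the coordinate system $x$ on $(\R^3,\go)$.} The domain $\Om$ then depends on $j$ and converges smoothly, and
$$z^\circ:=(\tg^\circ,\phi^\circ,\psi^\circ)\ \longrightarrow\ z_*:=(\delta,\phi_*,\psi_*)\qquad\mbox{in }C^2_{-q}\mbox{ and }C^\infty_{loc}.$$
Spinors are written in the Gram--Schmidt frame of the coordinates. Their components are defined up to sign, and we take the sign that is closer to $\psi_*$.

Put $Y=u-x$ and $P=(Y,\pd Y)$ on $\Om\cap X'$. Compose $u$ with the isometry that minimizes $\int_{B_{b_1}}|Y|^2dx$, which tends to the identity. Then
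\begin{equation}\label{normal}
Y\mbox{ is orthogonal in $L^2(B_{b_1})$ to the Euclidean Killing fields.}
\end{equation}
Let $\psi$ be the spinor of Fact \ref{witten} on $X'$ whose components tend to $\psi_*$. From now on, Lemma \ref{good} is applied to $z=(\tg,\phi,\psi)$ and the above $z^\circ$. On $\mathcal O$ we have $\phi=1/w$ and $g=\phi^4\tg$, and
\begin{equation}\label{point}
|\pd\tg|^2\le C\sum_\alpha\frac{|\na^2u^\alpha|^2}{|\na u^\alpha|},\qquad|\pd\psi|\le C(|\na\psi|+|\pd\tg|).
\end{equation}
So Fact \ref{bkks}, (\ref{Wmass}) and Lemmas \ref{cut}--\ref{rough} give
\begin{equation}\label{small}
\ep\to0,\qquad\int_{X'}|\na\psi|^2+\int_{X'\setminus G}|\na\phi|^2\to0 .
\end{equation}
By (\ref{visible}), Lemma \ref{good}(i) and interior estimates, $\xi\to0$ in $C^\infty_{loc}(\Om)$. In particular $\eta=1$ on $B_b$.

\begin{lemma}\label{position}
The field $Y/\ep$ is bounded in $C^\infty_{loc}(B_b)$. For any small fixed $c_0>0$, there are a set $\Om'\subset\Om\cap G$ and a Lipschitz vector field $\hat Y$ on $\Om$ such that $|P|\le c_0$ and $(\hat Y,\pd\hat Y)=P$ on $\Om'$, and
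$$|\Om\setminus\Om'|\le C\ep^6,\qquad\|P\|_{L^2(\Om')}\le C\ep,\qquad\int_{\Om\setminus\Om'}(|\hat Y|+|\pd\hat Y|)\le C\ep^4 .$$
\end{lemma}

\begin{proof}
On $\Om\cap\mathcal O$, the metric $g$ has components $\go(x)$ in the coordinates $x$, and $\go(u)+O(|\xi|)$ in the coordinates $u$. On $B_{b_1}$ this gives $\Lie_Yg_*=O(|\xi|)+o(1)|P|$. The Killing fields of $g_*$ on this ball are the rotations. So Korn's inequality and (\ref{normal}) give $\|P\|_{L^2(B_{b_1})}\le C\ep$.

The transformation law of the Christoffel symbols gives $|\pd P|\le C(|P|+|\xi|+|\pd\xi|)$ on $\Om\cap\mathcal O$. Hence the function $p=\eta\min(|P|,1)+1-\eta$, defined on all of $\Om$, satisfies $|\pd p|\le Cp+f$ with $\|f\|_{L^2(\Om)}\le C\ep$. Any such $p\ge0$ obeys
$$\|p\|_{H^1(\Om)}\le C\big(\|p\|_{L^2(B_{b_1})}+\|f\|_{L^2(\Om)}\big).$$
Otherwise Rellich's theorem would give a nonzero limit with $|\pd p|\le Cp$ that vanishes on $B_{b_1}$. This is impossible, since $\log(p+t)$ would be Lipschitz uniformly in $t>0$.

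Thus $\|p\|_{H^1}+\|p\|_{L^6}\le C\ep$. Take $\Om'=\{p<c_0\}\cap G$, and let $\hat Y$ be $Y$ times a cutoff function of $p$ that equals $1$ for $p\le c_0$ and $0$ for $p\ge2c_0$. The three estimates follow.

On $B_b$, the functions $w-w^\circ$ and $wu^\alpha-w^\circ x^\alpha$ lie in the kernel of the conformal Laplacian of $\go$ and are $O(\ep)$ in $L^2$. Interior estimates give the first claim.
\end{proof}

By Lemmas \ref{good} and \ref{position}, $(\eta,u)$ is a $C\ep^2$-chart. If $\ep=0$, then $\mathcal O=X'$ and $u$ is an isometry onto $(\R^3,\go)$, so the conclusion of Proposition \ref{key} holds. It therefore remains to derive a contradiction from the assumption
\begin{equation}\label{contra}
\ep>0\qquad\mbox{and}\qquad\m(g)-\m(\go)\le o(\ep^2).
\end{equation}

\section{Second Order Expansion of the Mass}\label{expand}

We identify $G$ with $\R^3\setminus\mathcal Z$. By Lemma \ref{good}, $\zeta/\ep$ is bounded in $W^{1,1}_{loc}$. So it converges in $L^1_{loc}$ to a limit $\dot z=(\tilde k,\dot\phi,\dot\psi)$. The same lemma shows that $\dot z\in\D$ and that
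\begin{equation}\label{limit}
1_G\,\xi/\ep\to\dot z\ \mbox{ in }L^2(\langle y\rangle^{-2-q}dy),\qquad d:=1_G\,(\pd\xi/\ep-\pd\dot z)\rightharpoonup0\ \mbox{ weakly in }L^2.
\end{equation}
For the first statement we use the $L^6$ bound and the fact that $\langle y\rangle^{-2-q}\in L^{3/2}$.

Consider densities $L=L_0(y,z)+L_1(y,z)\,\pd z+L_2(y,z)[\pd z,\pd z]$ that depend on $j$. We call $L$ {\em admissible} if each $L_l$, with its $z$-derivatives up to order three, is bounded by $C\varpi^{2-l}$ and converges locally uniformly. Let $\delta L$ be the first variation of $\int L\,dy$ at $z^\circ$. Let $Q_L(\dot z)$ be the coefficient of $t^2$ in the limit functional at $z_*+t\dot z$. Both are continuous on $\D$. So they can be computed on compactly supported variations, where divergences can be dropped.

\begin{lemma}\label{taylor}
If $L$ is admissible, then
$$\int_GL(z)\,dy=\int_{\R^3}L(z^\circ)\,dy+\delta L[\zeta]+\ep^2\Big\{Q_L(\dot z)+\int_GL_2(y,z)[d,d]\,dy+o(1)\Big\}.$$
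\end{lemma}

\begin{proof}
Expand $L(z^\circ+\xi)$ on $G$ by Taylor's formula. By Lemma \ref{good}(ii) and (iv), extending the integrals of the terms of order zero and one over $\mathcal Z$ costs $O(\ep^4)$. The remainder has the form
$$L_2(y,z)[\pd\xi,\pd\xi]+\varpi A_1[\xi,\pd\xi]+\varpi^2A_0[\xi,\xi].$$
Its coefficients are bounded, and they converge locally in measure to those of $Q_L$. Substitute $\pd\xi=\ep(\pd\dot z+d)$ and use (\ref{limit}).
\end{proof}

The map $u$ need not carry $\Om$ onto itself. The next lemma shows that the resulting errors are negligible.

\begin{lemma}\label{transfer}
Let $f$ be a sequence of smooth fields on $\R^3$ that vanish outside $\Om$, are bounded in $C^2$, and tend to $0$ in $C^2(\R^3\setminus B_{b_0})$. If $\|P\|_{L^2(B_{b_1})}=o(\ep)$, then
$$\int_{\R^3}f\cdot\zeta\,dy=\int_{\Om'}f(x)\cdot\xi(x)\,dx+o(\ep^2).$$
\end{lemma}

\begin{proof}
We take $c_0<b_1-b_0$ in Lemma \ref{position}. The left side is $\int_Gf(u)\cdot\xi\,dy+O(\ep^4)$. On $\Om'$,
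$$f(u)\det\pd u=f(x)+O(\hat P),\qquad|f(u)|^2\det\pd u=|f(x)|^2+\dv(|f|^2Y)+O(\hat P^2),$$
where $\hat P$ equals $|P|$ on $B_{b_1}$ and $o(1)|P|$ elsewhere. Thus $\|\hat P\|_{L^2(\Om')}=o(\ep)$. The first formula takes care of the integral over $\Om'$. The second one, with $\int_\Om\dv(|f|^2\hat Y)=0$, gives
$$\int_{G\setminus\Om'}|f(u)|^2dy\le\int_\Om|f|^2dx-\int_{\Om'}|f(u)|^2\det\pd u\,dx=o(\ep^2).$$
By the Cauchy--Schwarz inequality, the integral over $G\setminus\Om'$ is $o(\ep^2)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Assume (\ref{contra}). In components, $\na\psi=\Xi(z)\,\pd z$ is linear in $\pd z$. Put
$$\mathcal E=\int_G|\Xi(z)\,d|^2\,dy .$$

\vspace{.1cm}
\noindent\underline{Step 1}: {\em A change of variables.} Let $\theta\in C_c^\infty(B_b)$ equal $1$ near $\bar B_{b_1}$, and let $\dot Y=\lim Y/\ep$ on $B_b$. In Steps 2 and 3 we use $x+\theta Y$ in place of $x$ as coordinates on $(\R^3,\go)$. This changes the components of the reference fields by $\ep$ times smoothly convergent fields supported in $B_b$. Lemma \ref{position} remains valid, and now $P=0$ on $B_{b_1}$.

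We also use the variables $z'=(g,w,\psi)$ in place of $z$, keeping $\ep$, $\eta$ and $G$ as they are. The new difference $\xi'=(\xi'_g,\xi'_w,\xi'_\psi)$ is bounded on $\{\eta>0\}$, and $\|\xi'\|_{L^6}+\|\pd\xi'\|_{L^2}\le C\ep$ there. So Lemma \ref{good}(iv), (\ref{limit}) and Lemmas \ref{taylor} and \ref{transfer} hold for the corresponding objects $\zeta'$, $\dot z'$ and $d'$. By the chain rule and (\ref{limit}), $d'=(\pd z'/\pd z)\,d+o(1)$ in $L^2$. Hence $\mathcal E$ changes only by $o(1)$. The metric component of $\dot z'$ is
\begin{equation}\label{kprime}
h=\phi_*^4\tilde k+4\phi_*^3\dot\phi\,\delta+\Lie_{\theta\dot Y}g_*,\qquad\mbox{and}\qquad h=0\mbox{ on }B_{b_1}.
\end{equation}

\vspace{.1cm}
\noindent\underline{Step 2}: {\em The weighted spinor formula.} Define positive weights on $\R^3$ by
$$\chi=\frac V{w^\circ},\qquad W=\frac V{(w^\circ)^2|\psi^\circ|^2},$$
and transfer them to $X'$ by composing with $u$. They are bounded above and below, they tend to $1$ at infinity, and their derivatives in $y$ are $O(\varpi)$. From (\ref{Wmass}) and the identity $\int\chi\,d\mu=8\int\langle\na\chi,\na\phi\rangle+\mu(X')$ we get
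\begin{equation}\label{mass}
16\pi\m(g)=\int_{X'}\big(S_W-8\langle\na\chi,\na\phi\rangle\big)+\int_{X'}\chi\,d\mu .
\end{equation}
The same formula holds for $\go$, with last term $\int VR^\circ dv^\circ$. Here $R^\circ$ and $dv^\circ$ belong to $\go$.

By Lemma \ref{good}(iii) and (\ref{small}), the terms containing $\na W$ or $\na\chi$ contribute $o(\ep^2)$ on $X'\setminus G$. Hence
\begin{equation}\label{bad}
\int_{X'\setminus G}\big(S_W-8\langle\na\chi,\na\phi\rangle\big)\ge c\int_{X'\setminus G}|\na\psi|^2-o(\ep^2).
\end{equation}
On $G$ the first integrand in (\ref{mass}) is an admissible density $L$ in the variables $z'$, with $L_2[d',d']=4W|\Xi\,d'|^2\sqrt{\det\tg}$. For arbitrary fields $z'$, (\ref{SW}) and the conformal law for scalar curvature give
\begin{equation}\label{Ldiv}
L\,dy\ \equiv\ -\chi wR_g\,dv_g+\Big(\frac\chi w-W|\psi|^2\Big)R_{\tg}\,dv_{\tg}+4W|D\psi|^2\,dv_{\tg}.
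\end{equation}
The last two terms vanish to second order at the reference fields. So
$$\delta L[\zeta']=-\int T\cdot\zeta'_g\,dy-\int\chi\,\zeta'_w\,R^\circ dv^\circ,$$
where $k\mapsto\int T\cdot k\,dy$ is the first variation of $\int VR_g\,dv_g$ at $\go$. Because $\go$ is static on $E$, both $T$ and $R^\circ$ vanish outside $\Om$. Both tend to zero smoothly outside $B_{b_0}$. Thus Lemma \ref{transfer} applies to them.

On $\Om'$ we have $\xi'_g=-\Lie_Y\go+O(|P|^2)$. Diffeomorphism invariance gives
$$\int_\Om T\cdot\Lie_{\hat Y}\go\,dx=-\int_\Om(\hat YV)R^\circ dv^\circ.$$
Therefore, by Lemmas \ref{position} and \ref{transfer},
$$\delta L[\zeta']=-\int_{\Om'}(YV+\chi\xi'_w)\,R^\circ dv^\circ+o(\ep^2).$$
On the other hand, $\chi(u)\,d\mu=(V(u)+\chi(u)\xi'_w)R^\circ dv^\circ$ on $\Om'$. Hence
$$\int_{\Om'}\chi\,d\mu-\int VR^\circ dv^\circ=\int_{\Om'}(YV+\chi\xi'_w)\,R^\circ dv^\circ+o(\ep^2).$$
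The terms of first order cancel. Combining (\ref{contra}), (\ref{mass}), (\ref{bad}) and Lemma \ref{taylor}, we obtain
\begin{equation}\label{main}
Q_L(\dot z')+c\,\mathcal E+\frac c{\ep^2}\Big\{\int_{X'\setminus G}|\na\psi|^2+\mu(X'\setminus\Om')\Big\}\le o(1).
\end{equation}

\vspace{.1cm}
\noindent\underline{Step 3}: {\em The linearized equations.} The equation $D\psi=0$ holds on $G$ and for the reference fields. By (\ref{limit}), its linearization holds for $\dot z'$.

For either of the metrics $g$ and $\tg$, write $R\,dv=(\pd_\alpha A^\alpha+A_2)\,dy$, with $A^\alpha$ linear and $A_2$ quadratic in the first derivatives. Test against $\eta f(u)$, where $f\in C_c^\infty(\R^3)$, and integrate by parts. On $\{\eta>0\}\setminus G$ the resulting integrand is at most $C(1+|\pd\xi|^2)$, so this set contributes $O(\ep^2)$. Lemma \ref{taylor} then shows that $\int\eta f(u)R\,dv$ differs from its reference value by $\ep\int f\,(R\,dv)'[\dot z']+o(\ep)$.

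For $\tg$ this difference is zero. For $g$, note that $\mu(X'\setminus\Om')=O(\ep^2)$ by (\ref{main}). So
$$\int\eta f(u)R_g\,dv_g=\int_{\Om'}f(u)R^\circ dv^\circ+O(\ep^2)=\int fR^\circ dv^\circ+o(\ep).$$
Thus $(R\,dv)'[\dot z']=0$ for both metrics.

Now (\ref{Ldiv}) gives $Q_L(\dot z')=\Q(h)$. By (\ref{kprime}), Proposition \ref{stable} applies to $h$, so every term on the left of (\ref{main}) is nonnegative. We conclude that $h=\Lie_{Z'}g_*$ with $Z'=0$ on $B_{b_1}$, and that
\begin{equation}\label{vanish}
\mathcal E\to0,\qquad\int_{X'\setminus G}|\na\psi|^2+\mu(X'\setminus\Om')=o(\ep^2).
\end{equation}

\vspace{.1cm}
\noindent\underline{Step 4}: {\em The limit vanishes.} We return to the harmonic coordinates $x$ and the variables $z$. As in Step 3, $\dot z$ satisfies the linearizations of $D\psi=0$ and $R_{\tg}=0$, and now also that of $\Delta y^\alpha=0$. The last two say that $\dv\tilde k=\frac12d\tr\tilde k$ and $\Delta\tr\tilde k=0$ in the Euclidean metric. Since $\tilde k\in L^6$, it is transverse and trace-free.

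Put $Z=Z'-\theta\dot Y$. By (\ref{kprime}), $\tilde k-\Lie_Z\delta$ is pure trace, so the linearized Cotton tensor of $\tilde k$ vanishes. On transverse trace-free tensors this operator is a nonzero multiple of $\mathrm{curl}\,\Delta$. Hence $\Delta^2\tilde k=0$, and so $\tilde k=0$. Then $\dot\psi$ is a Euclidean harmonic spinor in $L^6$, so $\dot\psi=0$.

Now $Z$ is a conformal Killing field of $\R^3$, and $4\dot\phi/\phi_*=\frac23\dv Z+4Z\log\phi_*$ lies in $L^6$. This rules out a special conformal part of $Z$, and then a dilation. So $Z$ is a Euclidean Killing field. It equals $-\dot Y$ on $B_{b_1}$, and (\ref{normal}) gives $Z=0$. We have shown that
\begin{equation}\label{zero}
\dot z=0,\qquad\|P\|_{L^2(B_{b_1})}=o(\ep).
\end{equation}
In particular $d=\pd\xi/\ep$ on $G$.

\vspace{.1cm}
\noindent\underline{Step 5}: {\em No energy is left.} We show that each component of $\xi=(\xi_{\tg},\xi_\phi,\xi_\psi)$ contributes $o(\ep^2)$ to $\int_{\mathcal O}|\pd\xi|^2$. Put
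$$\mathcal B=\frac13\sum_\alpha\frac{|\na^2u^\alpha|^2}{|\na u^\alpha|},\qquad N^\circ=\frac13\sum_\alpha|\na x^\alpha|_{\tg^\circ},\qquad W'=\frac{N^\circ}{|\psi^\circ|^2}.$$
Fact \ref{bkks} and (\ref{Wmass}) give
$$\int_{X'}\mathcal B\le16\pi\m(\tg)=\int_{X'}S_{W'} .$$
Both integrands are admissible densities on $G$. By (\ref{SW})--(\ref{stern}), they have the same integral $16\pi\m(\tg^\circ)$ at $z^\circ$, and the same first variation $-\int N^\circ(R_{\tg}\,dv_{\tg})'$. Apply Lemma \ref{taylor} to both sides. By (\ref{vanish}), (\ref{zero}) and Lemma \ref{good}(iii), all remaining terms on the right are $o(\ep^2)$. By (\ref{point}), the principal part of $\mathcal B$ is positive definite in $\pd\tg$. Hence
$$\int_G|\pd\xi_{\tg}|^2+\int_{X'\setminus G}\mathcal B=o(\ep^2).$$
Since $\mathcal E\to0$, it follows that $\int_G|\pd\xi_\psi|^2=o(\ep^2)$. The same bounds hold on $\mathcal O\setminus G$, by (\ref{point}), (\ref{vanish}) and Lemma \ref{good}(iii).

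For the last component, use (\ref{energy}) with $f=\phi^\circ$. The function $\vp$ is bounded and equals $\xi_\phi$ on $\mathcal O$. By (\ref{limit}), (\ref{vanish}) and (\ref{zero}),
$$\int\vp\,d\mu=\int_{\Om'}\xi_\phi\,w^\circ R^\circ dv^\circ+o(\ep^2).$$
The other term in (\ref{energy}) contributes $O(\ep^4)$ on $X'\setminus G$. On $G$, because the coordinates $x$ are harmonic for $\tg^\circ$,
$$8\tg^{\alpha\beta}\pd_\alpha\pd_\beta\phi^\circ\,dv=-w^\circ R^\circ dv^\circ+O(\langle y\rangle^{-2-q}|\xi|)\,dy .$$
So that term equals $-\int\zeta_\phi\,w^\circ R^\circ dv^\circ+o(\ep^2)$. By Lemma \ref{transfer}, the sum of the two terms is $o(\ep^2)$.

Altogether $\ep^2=\int_{\mathcal O}|\pd\xi|^2=o(\ep^2)$, which contradicts (\ref{contra}).
\end{proof}

\section{Proof of the Main Theorem}\label{final}

Both theorems follow from one statement.

\begin{proposition}\label{least}
Let $(\gamma_j,H_j)$ converge smoothly to the data of $g_m$. Let $(M_j,g_j)$ be extensions of $(\gamma_j,H_j)$ such that the glued manifolds $(\Om,\go_j)\cup(M_j,g_j)$ satisfy (\ref{area}). Then, for large $j$, either $\m(g_j)>\m(\go_j)$ or there is an isometry from $(M_j,g_j)$ onto $(E,\go_j)$ that fixes $\Si$.
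\end{proposition}

\begin{proof}
Suppose that both alternatives fail along a subsequence. Let $g_j^{(i)}$ be the metrics of the Reduction Lemma. By Lemma \ref{rigid}, there is $\sigma_j\in(0,1)$ such that $g_j^{(i)}$ has no $\sigma_j$-chart for large $i$. Choose such an $i=i(j)$ so large that $\m(g_j^{(i)})\le\m(\go_j)+\sigma_j/j$ and $g_j^{(i)}$ is $(1+1/j)$-bi-Lipschitz to the glued metric. Since $\m(\go_j)\to m$, Proposition \ref{key} applies to these metrics. It gives a $C\sigma_j/j$-chart for arbitrarily large $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (a) was proved in Section \ref{linear}. For (b), it suffices to check (\ref{area}) for any sequence of extensions with $\Si$ outer-minimizing. Let $F\supset B_b$ be a compact region in the glued manifold. Comparing $\Si$ with $\pd(F\cup\Om)$ gives $|\pd F\setminus\Om|\ge|F\cap\Si|$. Each radial ray from $S_b$ either meets $\pd F\cap\Om$ or leaves $\Om$ through $F\cap\Si$. The radial projection of $\{r\ge b\}$ onto $S_b$ does not increase $g_m$-area. So $|\pd F|\ge(1-o(1))|S_b|_{g_m}$, as required.

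For (c), we must show that $\Si$ is outer-minimizing for $\go_j$ when $j$ is large. Least area enclosures of $\Si$ for $\go_j$ exist and stay in a fixed ball, since large coordinate spheres are mean convex. Any limit of them is a least area enclosure for $g_m$, and hence equals $\Si$. By the density estimates, they eventually lie in a thin collar of $\Si$. This collar is foliated by strictly mean convex surfaces, so the enclosures coincide with $\Si$. Now (c) follows from (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{original}]
We claim that there is $b>a$ such that $S_b$ is outer-minimizing in every member of $\mathcal{PM}$, once $g_\Om$ is close enough to $g_m$. If not, there are counterexamples with radii $r_i\downarrow a$ and with $g_\Om\to g_m$ so fast that $S_r\cap\Om$ is strictly mean convex for all $r\ge r_i$. Let $\Si_i\ne S_{r_i}$ be a least area enclosure of $S_{r_i}$. It is $C^{1,1}$, and it is minimal away from $S_{r_i}$ \cite{HI}.

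A component of $\Si_i$ that missed $S_{r_i}$ would be a closed minimal surface. It would lie in $\Om$, and this contradicts the maximum principle at its point of largest $r$. So every component touches $S_{r_i}$. Inside $\Om$ the $\Si_i$ are uniformly almost minimizing, and their mean curvature tends to zero. They subconverge to a minimal surface that touches $S_a$ from outside, and hence contains $S_a$. The limit has area at most $|S_a|$, so it equals $S_a$. By the density estimates, all components of $\Si_i$ eventually lie near $S_a$. The maximum principle then gives $\Si_i=S_{r_i}$, which proves the claim.

The part of a member of $\mathcal{PM}$ outside $\Si$ is an extension of $(\gamma,H)$. By the claim, (\ref{area}) holds along any sequence with $g_\Om\to g_m$. So Proposition \ref{least} shows that the infimum is at least $\m(\go)$.

For the reverse inequality, apply the Reduction Lemma to $g_\Om$ and $(E,\go)$. The glued metric is close to $g_m$ in the Lipschitz norm, after a small change of coordinates near $\Si$. Moving and mollifying the corner preserve this closeness. The conformal factors tend to $1$, and their gradients tend to $0$ in $C^0_{-1-q}$. Hence all spheres $S_r$ with $r\ge b$ are strictly mean convex for $g^{(i)}$, and every closed minimal surface lies in $B_b$. So $g^{(i)}\in\mathcal{PM}$ for large $i$, and $\m(g^{(i)})\to\m(\go)$.
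\end{proof}

\begin{thebibliography}{99}

\bibitem{AAEH} Alexakis, S., An, Z., Ellithy, A., Huang, L.-H.: Existence of static vacuum extensions for Bartnik boundary data near Schwarzschild spheres. arXiv:2411.02802

\bibitem{AH22} An, Z., Huang, L.-H.: Existence of static vacuum extensions with prescribed Bartnik boundary data. Camb. J. Math. {\bf 10}, 1--68 (2022)

\bibitem{AH24} An, Z., Huang, L.-H.: Static vacuum extensions with prescribed Bartnik boundary data near a general static vacuum metric. Ann. PDE {\bf 10}, Paper No. 6 (2024)

\bibitem{AH26} An, Z., Huang, L.-H.: Strict stability of the ADM mass and static vacuum extensions. arXiv:2609.28101

\bibitem{A15} Anderson, M.T.: Local existence and uniqueness for exterior static vacuum Einstein metrics. Proc. Amer. Math. Soc. {\bf 143}, 3091--3096 (2015)

\bibitem{A23} Anderson, M.T.: The Bartnik quasi-local mass conjectures. arXiv:2308.01202

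\bibitem{AJ} Anderson, M.T., Jauregui, J.L.: Embeddings, immersions and the Bartnik quasi-local mass conjectures. Ann. Henri Poincar\'e {\bf 20}, 1651--1698 (2019)

\bibitem{AK} Anderson, M.T., Khuri, M.A.: On the Bartnik extension problem for the static vacuum Einstein equations. Class. Quantum Grav. {\bf 30}, 125005 (2013)

\bibitem{B89} Bartnik, R.: New definition of quasilocal mass. Phys. Rev. Lett. {\bf 62}, 2346--2348 (1989)

\bibitem{B93} Bartnik, R.: Quasi-spherical metrics and prescribed scalar curvature. J. Differential Geom. {\bf 37}, 31--71 (1993)

\bibitem{B02} Bartnik, R.: Mass and 3-metrics of non-negative scalar curvature. In: Proceedings of the International Congress of Mathematicians, Vol. II (Beijing, 2002), pp. 231--240

\bibitem{BE} Bianchi, G., Egnell, H.: A note on the Sobolev inequality. J. Funct. Anal. {\bf 100}, 18--24 (1991)

\bibitem{Bray} Bray, H.L.: Proof of the Riemannian Penrose inequality using the positive mass theorem. J. Differential Geom. {\bf 59}, 177--267 (2001)

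\bibitem{BKKS} Bray, H.L., Kazaras, D.P., Khuri, M.A., Stern, D.L.: Harmonic functions and the mass of 3-dimensional asymptotically flat Riemannian manifolds. J. Geom. Anal. {\bf 32}, Paper No. 184 (2022)

\bibitem{Corvino} Corvino, J.: Scalar curvature deformation and a gluing construction for the Einstein constraint equations. Commun. Math. Phys. {\bf 214}, 137--189 (2000)

\bibitem{Dong} Dong, C.: Stability for the 3D Riemannian Penrose inequality. arXiv:2402.10299

\bibitem{DS} Dong, C., Song, A.: Stability of Euclidean 3-space for the positive mass theorem. arXiv:2302.07414

\bibitem{El} Ellithy, A.: Local well-posedness of the Bartnik static extension problem near Schwarzschild spheres. arXiv:2411.02801

\bibitem{GHHP} Gibbons, G.W., Hawking, S.W., Horowitz, G.T., Perry, M.J.: Positive mass theorems for black holes. Commun. Math. Phys. {\bf 88}, 295--308 (1983)

\bibitem{Herzlich} Herzlich, M.: The positive mass theorem for black holes revisited. J. Geom. Phys. {\bf 26}, 97--111 (1998)

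\bibitem{HI} Huisken, G., Ilmanen, T.: The inverse mean curvature flow and the Riemannian Penrose inequality. J. Differential Geom. {\bf 59}, 353--437 (2001)

\bibitem{J} Jauregui, J.L.: Smoothing the Bartnik boundary conditions and other results on Bartnik's quasi-local mass. J. Geom. Phys. {\bf 136}, 228--243 (2019)

\bibitem{Mc} McCormick, S.: Gluing Bartnik extensions, continuity of the Bartnik mass, and the equivalence of definitions. Pacific J. Math. {\bf 304}, 629--653 (2020)

\bibitem{M02} Miao, P.: Positive mass theorem on manifolds admitting corners along a hypersurface. Adv. Theor. Math. Phys. {\bf 6}, 1163--1182 (2002)

\bibitem{M03} Miao, P.: On existence of static metric extensions in general relativity. Commun. Math. Phys. {\bf 241}, 27--46 (2003)

\bibitem{Moncrief} Moncrief, V.: Gravitational perturbations of spherically symmetric systems. I. The exterior problem. Ann. Phys. {\bf 88}, 323--342 (1974)

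\bibitem{RW} Regge, T., Wheeler, J.A.: Stability of a Schwarzschild singularity. Phys. Rev. {\bf 108}, 1063--1069 (1957)

\bibitem{Witten} Witten, E.: A new proof of the positive energy theorem. Commun. Math. Phys. {\bf 80}, 381--402 (1981)

\end{thebibliography}

\end{document}
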